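\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\CS}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Rational curves and Tyurin degenerations]{Rational Curves on Calabi--Yau Threefolds\\ with a Tyurin Degeneration}
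\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Every projective K3 surface contains a rational curve \cite{MM}. Whether this remains true one dimension higher is an old open problem; see \cite{Wi, Vo, DF}. The expected answer is as follows.

\begin{conj}\label{C:MAIN}
Every Calabi--Yau threefold contains a rational curve, and rational curves are Zariski dense on its very general deformation.
\end{conj}

The general results in this direction start from a divisor that is not ample.

\begin{thm}[{\cite{Wi, HW, Pe, Og, DF}}]
A Calabi--Yau threefold $X$ contains a rational curve in each of the following cases: $\rho(X)\ge 14$; $X$ has a nonzero effective divisor that is not ample; $\rho(X)\ge 5$ and $X$ has a nonzero nef divisor that is not ample.
\end{thm}

These criteria say nothing when $\rho(X)=1$, and they do not give density. In Picard number one, rational curves have been found family by family, from equations. Clemens \cite{Cl1} and Katz \cite{Ka} constructed infinitely many on the general quintic by specializing to a nodal quintic that contains a K3 surface. Their method was extended to other complete intersections in \cite{EJS}.

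We prove Conjecture \ref{C:MAIN} for a class of threefolds that goes back to Tyurin \cite{Ty}; we follow the definition in \cite{DHT}. A \emph{projective Tyurin degeneration} is a projective morphism from a complex manifold to a disk such that
\begin{enumerate}
\item the fibers over $t\ne0$ are Calabi--Yau threefolds;
\item the central fiber is a reduced union $Y_1\cup Y_2$ of two smooth threefolds with $H^j(\CO_{Y_i})=0$ for $j>0$;
\item $Y_1$ and $Y_2$ meet transversely along a K3 surface $S$ that is anticanonical in both.
\end{enumerate}

\begin{thm}\label{T:MAIN}
Let $X$ be a smooth fiber of a projective Tyurin degeneration. Then $X$ contains a rational curve, and the rational curves on a very general deformation of $X$ are Zariski dense.
\end{thm}

There is no hypothesis on the Picard number of $X$ or of $S$, and no positivity is required of $-K_{Y_i}$. The theorem covers the family of quintics, and every simply connected threefold obtained from such a union $Y_1\cup Y_2$ by the smoothing theorem of Kawamata and Namikawa \cite{KN}. Examples of Picard number one are constructed in this way in \cite{Le}. The conjecture remains open for threefolds with no such degeneration, for instance rigid ones.

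Our limiting curves lie in $S$. If the normal bundle of $S$ has degree zero on a rational curve, the curve may move off $S$ in a one-parameter family. The obstruction to carrying this family to nearby fibers is a $1$-form on the parameter curve. We compare two such curves. The first, $R$, survives in all deformations of $Y_1\cup Y_2$, and its form has no residue. The second, $R'$, exists only after reduction modulo a prime, and its form has a simple pole. The obstruction for $R\cup R'$ combines the two forms with independent coefficients, and this forces a rational curve on the generic fiber. To achieve degree zero, we modify one of the $Y_i$ along curves in $S$ supplied by the minimal model program.

Several ingredients have precedents. Chen \cite{Ch} found rational curves in every multiple of the polarization of a general K3 surface by means of a degeneration with two components. Limits of rational curves on certain reducible Calabi--Yau threefolds were studied by Zahariuc \cite{Za}. Smoothing a union of two rational curves whose classes do not deform separately is the method of \cite{MM}. Obtaining such classes by reduction modulo $p$ is due to Bogomolov, Hassett and Tschinkel \cite{BHT}, and was developed in \cite{LL, CGL}. The relation between obstructions and integrals of the holomorphic $3$-form is due to Clemens \cite{Cl2}.

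\medskip\noindent{\bf Conventions.}
\begin{enumerate}
\item A Calabi--Yau threefold is a simply connected smooth complex projective threefold with trivial canonical bundle.
\item An \emph{immersed tree} is an unramified map $f$ from a connected projective nodal curve $C$ of arithmetic genus $0$, such that $f$ has no automorphisms. Its normal bundle is $N_f$.
\item An elliptic pencil need not have a section. A \emph{nodal fiber} is a fiber of type $\mathrm I_1$.
\item We write $x\asymp y$ if $x=O(y)$ and $y=O(x)$, with constants independent of the prime $p$.
\end{enumerate}

\section{Preliminaries}

We prepare four independent tools. Fix a projective Tyurin degeneration with central fiber $X_0=Y_1\cup Y_2$. Let $\Lambda\subset H^2(S,\BZ)$ be the saturation of the sum of the images of $\Pic Y_1$ and $\Pic Y_2$. The normal bundles $N_i=N_{S/Y_i}$ lie in $\Lambda$, and $N_1+N_2=0$.

\subsection{Deformations of the central fiber}

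\begin{prop}\label{P:FAMILY}
There are a smooth connected variety $B$, a function $t$ on $B$ with smooth connected zero divisor $B_0$, and a flat projective morphism $\X\to B$ having $X_0$ as a fiber, with the following properties.
\begin{enumerate}
\item $\X$ is smooth, and so are the fibers over $B\setminus B_0$. The divisor of $t$ on $\X$ is $\Y_1+\Y_2$, where the $\Y_i$ are smooth over $B_0$ and meet transversely in a family $\CS\to B_0$ of K3 surfaces. The sheaf $\omega_{\X/B}$ has a nowhere vanishing section $\Omega$.
\item The period map of $\CS\to B_0$ is a submersion to the period domain of $\Lambda^\perp$. In particular the geometric generic fiber has Picard lattice $\Lambda$.
\item Each smooth fiber of the given degeneration is a specialization of the generic fiber of $\X\to B$, and the family is complete over $B\setminus B_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $H^1(\CO_{X_0})=H^2(\CO_{X_0})=0$ and $\omega_{X_0}\cong\CO_{X_0}$. Give $X_0$ the logarithmic structure induced by the degeneration, and let $T^{\log}$ be its logarithmic tangent bundle. The logarithmic deformations of $X_0$ are unobstructed (\cite[\S4]{KN}; see also \cite{FP}). So they have a hull $\BC[[t,b_1,\dots,b_m]]$, with $m=h^1(T^{\log})$. An ample line bundle extends, so the formal family is projective. The completion of the given degeneration is a pullback of it.

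Apply Artin approximation \cite{Ar} to this family, together with the divisors $\Y_i$ and the relation $\operatorname{div}(t)=\Y_1+\Y_2$. We get a family over an \'etale neighborhood $B$ of the origin in $\mathbb A^{m+1}$ that agrees with the formal one to first order, and hence is again a hull. The logarithmic Kodaira--Spencer map is surjective at the origin. By cohomology and base change it is surjective nearby. After shrinking $B$, this gives (1) and (3).

Line bundles on $Y_i$ deform, so the periods stay orthogonal to $\Lambda$. Since $T_{Y_i}(-S)\cong\Omega^2_{Y_i}$, there is an exact sequence
$$H^1(T_{Y_i}(-\log S))\to H^1(T_S)\to H^2(\Omega^2_{Y_i}).$$
As in \cite{Be}, the second map is dual to the restriction $H^{1,1}(Y_i)\to H^{1,1}(S)$. So a class in $H^1(T_S)$ orthogonal to $\Lambda$ lifts to $H^1(T_{Y_i}(-\log S))$ for both $i$. Now use
$$0\to T^{\log}\to T_{Y_1}(-\log S)\oplus T_{Y_2}(-\log S)\to T^{\log}|_S\to0.$$
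The last term is an extension of $T_S$ by $\CO_S$, so its $H^1$ injects into $H^1(T_S)$. The two lifts therefore come from $H^1(T^{\log})$. This proves (2).
\end{proof}

\subsection{Changing the normal bundle of the double surface}

Let $Y$ be either component of a fiber over $B_0$, let $S$ be the double surface, and put $N=N_{S/Y}$. Blowing up a curve in $S$ subtracts that curve from $N$. We want to undo such blowups at points of our choice. A nonseparated space keeps all the choices available at once.

\begin{prop}\label{P:TWIST}
There are an effective divisor $\Gamma=\sum e_j\Gamma_j$ on $S$, possibly zero, a smooth quasi-separated algebraic space $Y^\sharp$ of finite type containing $Y$ as a dense open subspace, and a smooth divisor $S^\sharp\subset Y^\sharp$, such that:
\begin{enumerate}
\item $Y^\sharp\setminus S^\sharp=Y\setminus S$, and the identity of $S$ extends to an \'etale map $r:S^\sharp\to S$ that is an isomorphism over $S\setminus\Gamma$;
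\item over all but finitely many points of $\Gamma_j$ there is a point of $S^\sharp$ near which the normal bundle $N^\sharp$ of $S^\sharp$ equals $r^*N(e_j\Gamma_j)$, compatibly with their identification away from $\Gamma$;
\item $(N+\Gamma)\cdot h>0$ for some ample class $h$ on $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $K_Y=-S$, the minimal model program takes $Y$ to a $\BQ$-factorial terminal Mori fiber space $\pi:Y'\to V$. The transform of $S$ is positive on every extremal ray contracted along the way. So it is never contracted, and it contains the center of every divisorial contraction and every flipped curve. Let $S'\subset Y'$ be its final transform. Then $Y'\dashrightarrow Y$ is an open immersion outside a proper closed subset of $S'$.

All steps are crepant for $K+S\sim0$. Hence $(Y',S')$ is plt and $S'$ is normal. By adjunction $S'$ has canonical singularities, and $S$ is its minimal resolution $\mu:S\to S'$. Both $Y'$ and $S'$ are smooth outside a finite set. Put $N'=S'|_{S'}$. Over the complement of that finite set we have $N'=N(\Gamma')$ for some divisor $\Gamma'$.

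Suppose $\dim V\le1$. Let $h'$ be $N'$ if $V$ is a point, and the class of a fiber of $S'\to V$ otherwise. Then $h'$ is nef and $N'\cdot h'>0$. Set $\Gamma''=0$.

Suppose $\dim V=2$. Let $\Delta\subset V$ be the discriminant curve of the conic bundle $\pi$, and let $\Gamma''$ be the reduced union of the curves in $S'$ that dominate a component of $\Delta$. Take $H$ very ample on $V$ and put $h'=\pi^*H|_{S'}$. Then
$$N'\cdot h'=K_{Y'}^2\cdot\pi^*H=-(4K_V+\Delta)\cdot H,\qquad \Gamma''\cdot h'\ge\Delta\cdot H.$$
Thus $(N'+\Gamma'')\cdot h'\ge-4K_V\cdot H$. We claim that this is positive. The map $S\to V$ has degree two, so $-K_V$ is $\BQ$-effective, and the claim can fail only if $K_V\equiv0$. The surface $V$ has Du Val singularities \cite[Theorem 1.2.7]{MP}, and its resolution carries no holomorphic forms because $Y$ carries none. So $V$ would be birational to an Enriques surface, and $Y$ would have a connected \'etale double cover. This cover splits over $S$, so it extends to $Y_1\cup Y_2$. It then extends to a connected cover of the nearby smooth fibers, which are simply connected. The claim follows.

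In all cases $(N+\Gamma'+\Gamma'')\cdot\mu^*h'>0$ on $S$, where we take strict transforms. The inequality persists for an ample rational class $h$ near $\mu^*h'$. Let $\Gamma$ be the positive part of $\Gamma'+\Gamma''$. Then (3) holds.

We now choose a smooth threefold $P_j$ for each $\Gamma_j$. If $\Gamma_j\not\subset\Gamma''$, let $P_j$ be a small open neighborhood in $Y'$ of the generic point of $\Gamma_j$. If $\Gamma_j\subset\Gamma''$, make an \'etale base change near the generic point of $\pi(\Gamma_j)$ that separates the two components of the singular conics. Contract a family of components that contains a lift of $\Gamma_j$. Each contracted line meets $S'$ once, transversely. So $S'$ maps isomorphically near this lift, and its normal bundle increases by $\Gamma_j$. Let $P_j$ be a small neighborhood of the generic point of the image curve.

In both cases $P_j$ contains a smooth surface \'etale over $S$, with normal bundle $N(e_j\Gamma_j)$. The complement $P_j^\circ$ of the curve over $\Gamma_j$ is \'etale over $Y$. Let $Y^\sharp$ be the quotient of $Y\sqcup\bigsqcup P_j$ by the \'etale equivalence relation generated by the maps $P_j^\circ\to Y$. It satisfies (1) and (2).
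\end{proof}

As $Y^\sharp\setminus Y$ has codimension two, $\Omega$ extends to a nowhere vanishing section of $\omega_{Y^\sharp}(S^\sharp)$.

\subsection{Obstructions for immersed trees}\label{S:OB}

Let $W$ be a quasi-separated algebraic space, smooth of finite type over a base scheme. The immersed trees in its fibers form an algebraic space locally of finite type. Separatedness is not needed for this \cite[Theorem 1.2]{HR}. \'Etale locally at $f$, this space is cut out by $h^1(N_f)$ equations in a smooth scheme of relative dimension $h^0(N_f)$. Given a square-zero extension of the base with ideal $J$, a family $f$ lifts if and only if a class $\ob(f)\in H^1(N_f)\otimes J$ vanishes.

Suppose the fibers of $W$ are threefolds and $f^*\omega_W$ is trivialized by $\Omega$. Then $\det N_f\cong\omega_C$, so $H^1(N_f)$ is dual to $H^0(N_f)$. A first order deformation $v\in H^0(N_f)$ gives an element $\langle\ob(f),v\rangle\in J$. Here $v$ need only be defined modulo the annihilator of $J$.

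\begin{lem}\label{L:ADD}
Let $f=f_1\cup f_2$, where the domains $C_1,C_2$ are smooth and meet along a section. If $v$ preserves the node and induces $v_i$ on $f_i$, then
$$\langle\ob(f),v\rangle=\langle\ob(f_1),v_1\rangle+\langle\ob(f_2),v_2\rangle.$$
\end{lem}

\begin{proof}
Working \'etale locally on the base, choose a section $x_i$ of $C_i$ away from the node. Lift $f$ on the affine curve $C\setminus\{x_1,x_2\}$, keeping the node, and lift it near each $x_i$. The two lifts differ by a section $\xi_i$ of $N_f\otimes J$ on a punctured neighborhood of $x_i$. The pair $(\xi_1,\xi_2)$ represents $\ob(f)$, and $\xi_i$ represents $\ob(f_i)$. Both sides of the formula equal $\sum_i\Res_{x_i}\Omega(v,\xi_i,df)$.
\end{proof}

We also need a standard case of semiregularity, valid in any characteristic (compare \cite{BHT}).

\begin{lem}\label{L:SEMIREG}
Let $f$ be an immersed tree in a fiber of a family of K3 surfaces, birational onto its image $D$. If $\CO(D)$ extends to the family, the space of immersed trees is \'etale over the base at $f$.
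\end{lem}

\begin{proof}
Here $N_f=\omega_C$ has no sections. Local lifts of $f$ give local lifts of the divisor $D$, by multiplying the equations of the branches. So the isomorphisms
$$H^1(\omega_C)\to H^1(\omega_D)=H^1(\CO_D(D))\to H^2(\CO)$$
take $\ob(f)$ to the obstruction to lifting $D$, and then to the obstruction to lifting $\CO(D)$. The latter vanishes.
\end{proof}

\subsection{Elliptic pencils on supersingular K3 surfaces}

\begin{lem}\label{L:PENCIL}
Let $S_*$ be a K3 surface over a number field whose geometric Picard lattice $\Lambda'$ has rank $20$. Let $h\in\Lambda'$ be ample and let $0\ne\nu_0\in\Lambda'\cap h^\perp$. There is a positive integer $c_0$ with the following property. Given positive integers $n,E$ and $\varepsilon>0$, for infinitely many primes $p$ there are a reduction $\bar S$ of $S_*$ over $\Fp$, an integer $a\asymp\sqrt p$ divisible by $c_0E$, and distinct classes
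$$F_i^\pm=ah\pm(\kappa_i+\tau)\in\Pic\bar S,\qquad 1\le i\le n,$$
such that:
\begin{enumerate}
\item $\kappa_i\in\Lambda'$ is orthogonal to $h$ and $\nu_0$, with $\kappa_i^2=O(a)$, and $\tau\ne0$ is orthogonal to $\Lambda'$;
\item $F_i^\pm=c_iG_i^\pm$, where $c_i\mid c_0$ and $|G_i^\pm|$ is an elliptic pencil;
\item $F_i^+\cdot F_j^+=F_i^-\cdot F_j^-\le\varepsilon a$;
\item each pencil has at least six nodal fibers, and at least eight if $-\nu_0^2/2$ is not a square in $\BQ$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two known facts. First, for infinitely many $p$ there is a reduction $\bar S$ whose Picard lattice has rank $22$ and discriminant group $(\BZ/p)^2$ \cite[Theorem 1]{Sh}. Second, let $L$ be a negative definite lattice of rank at least $5$. There is a positive integer $q$ such that, for every nonempty open subset $O$ of the unit sphere in $L_\BR$, the number of $\kappa\in L$ with $\kappa^2=-m$ and $\kappa/\sqrt m\in O$ tends to infinity as $m\to\infty$ through multiples of $q$ \cite[Chapter 11]{Iw}.

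Take $L=\Lambda'\cap\langle h,\nu_0\rangle^\perp$, $d=|\disc\Lambda'|$ and $c_0=qd$. Let $p$ be large, and let $T$ be the orthogonal complement of $\Lambda'$ in $\Pic\bar S$. It is negative definite of rank two, its form is divisible by $p$, and $p^2\le\disc T\le dp^2$. Let $\tau$ be $q$ times a shortest nonzero vector of $T$, so that $-\tau^2\asymp p$. Let $a$ be the least positive multiple of $c_0E$ with
$$m:=a^2h^2+\tau^2\ge a.$$
Then $a\asymp\sqrt p$, $m\asymp a$ and $q\mid m$. For $\kappa\in L$ with $\kappa^2=-m$, the class $F=ah\pm(\kappa+\tau)$ has square zero.

\smallskip\noindent\emph{Step 1.} Put $C_0=\max(2,-\nu_0^2)$. We show that there is a finite set $\Sigma\subset\Lambda'_\BQ$, independent of $p$ and $\kappa$, such that every $\alpha\in\Pic\bar S$ with
\begin{equation}\label{E:ALPHA}
\alpha^2\ge-C_0,\qquad\alpha\cdot h\ge0,\qquad\alpha\cdot F\le0
\end{equation}
has the form $\alpha=xF+\nu$ with $x\in c_0^{-1}\BZ$ and $\nu\in\Sigma$.

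Use the Euclidean norm obtained by reversing the sign of the form on $h^\perp$. Write $\alpha=x'F+w$ with $x'\ge0$ and $w\cdot h=0$. Then
$$\|w\|^2=-\alpha^2+2x'\,\alpha\cdot F\le C_0.$$
So the projection of $\alpha$ to $T_\BR$ lies within $\sqrt{C_0}$ of $x'\tau$. This projection belongs to $d^{-1}T$, and the points of $d^{-1}T$ off the line $\BR\tau$ are at distance at least a constant times $\sqrt p$ from that line. Hence the projection is $x\tau$, with $x\in c_0^{-1}\BZ$ and $|x-x'|\,\|\tau\|\le\sqrt{C_0}$. Since $\|F\|\asymp\|\tau\|$, the vector $\nu=\alpha-xF\in c_0^{-1}\Lambda'$ is bounded.

\smallskip\noindent\emph{Step 2.} Choose a small ball $O$ whose closure avoids $\nu^\perp$ for every $\nu\in\Sigma$ not orthogonal to $L$. Choose distinct $\kappa_1,\dots,\kappa_n\in L$ of square $-m$ with $\kappa_i/\sqrt m\in O$. Then (1) holds. So does (3) if $O$ is small enough, because $F_i^\pm\cdot F_j^\pm=-(\kappa_i-\kappa_j)^2/2$.

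Let $F=F_i^\pm$, and let $\alpha=xF+\nu$ satisfy \eqref{E:ALPHA}. We claim that
\begin{equation}\label{E:SHORT}
\nu\in\BQ\nu_0\qquad\text{if $\alpha\cdot h>0$ or $\alpha\cdot F=0$}.
\end{equation}
We have $\alpha\cdot F=\nu\cdot F=a\,h\cdot\nu\pm\kappa_i\cdot\nu$. If $x=0$ and $\alpha\cdot h>0$, this number is positive for large $p$, contrary to \eqref{E:ALPHA}. If $x\ne0$, it equals $(\alpha^2-\nu^2)/2x$, and $-C_0\le\alpha^2\le0$ by the Hodge index theorem. So $\nu\cdot F$ is bounded in all the cases of \eqref{E:SHORT}. For large $p$ this forces $h\cdot\nu=0$, and then $\nu\perp L$ by the choice of $O$. This proves \eqref{E:SHORT}.

Since $\nu_0\cdot F=0$, no $(-2)$-curve is negative on $F$. So $F$ is nef, and $F=cG$ for an elliptic pencil $|G|$. Projecting to $T_\BQ$ shows that $c\mid c_0$. As $F_i^++F_i^-$ is divisible by $c_0$, the two signs give the same $c$. This proves (2).

\smallskip\noindent\emph{Step 3.} By \eqref{E:SHORT}, the pencil has at most one reducible fiber, and such a fiber has two components. There is none if $-\nu_0^2/2$ is not a square. The Jacobian fibration is a K3 surface with the same singular fibers \cite[Chapter 11]{Hu}. Its Weierstrass coefficient $g_2$ has degree $8$, and its discriminant has degree $24$.

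Suppose $g_2=0$. Then types $\mathrm I_2$ and $\mathrm{III}$ cannot occur, so all fibers are irreducible. By Tsen's theorem the Mordell--Weil group of the Jacobian is $G^\perp/\BZ G$, with height $-\alpha^2$. Complex multiplication by a cube root of unity takes $\nu_0$ to a linearly independent class of the same height. This contradicts \eqref{E:SHORT}.

So $g_2\ne0$, and there are at most eight additive fibers. The number of nodal fibers is at least $24-16=8$ if no fiber is reducible, at least $6$ if there is a fiber of type $\mathrm I_2$, and at least $7$ if there is one of type $\mathrm{III}$.
\end{proof}

\section{Limiting Rational Curves}

\subsection{The family over the integers}\label{S:SETUP}

Consider the geometric generic fiber over $B_0$ of the family in Proposition \ref{P:FAMILY}. Its ground field is isomorphic to $\BC$. We choose a component $Y$, with $N=N_{S/Y}$, and an ample class $h\in\Lambda$ as follows.

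\emph{Case A: $N_1\cdot h=0$ for some ample $h$.} Take this $h$, and put $Y^\sharp=Y=Y_1$ and $\Gamma=0$.

\emph{Case B: there is no such $h$.} After renumbering, $N_1$ is negative on the whole ample cone. Apply Proposition \ref{P:TWIST} to $Y=Y_1$. We obtain $Y^\sharp$, $\Gamma$ and $h$ with
\begin{equation}\label{E:BETWEEN}
N\cdot h<0<(N+\Gamma)\cdot h.
\end{equation}
If $\Lambda$ has rank at least two, we also arrange that $\nu_0=h^2N-(h\cdot N)h$ is nonzero and $-\nu_0^2/2$ is not a square. Indeed, $-\nu_0^2=h^2\bigl((h\cdot N)^2-h^2N^2\bigr)$ is the product of a nondegenerate quadratic form in $h$ and a nonzero degenerate one. It is therefore not a constant times a square, and Hilbert's irreducibility theorem gives a suitable $h$ in the open cone \eqref{E:BETWEEN}.

Fix a proper closed subset of the generic fiber of $\X\to B$. Our aim is to find a rational curve outside it. Spread out all these data over a finitely generated subring of $\BC$. From now on $B$ and $B_0$ are integral affine schemes, smooth over $\BZ$. To \emph{shrink} $B$ means to replace it by an \'etale $B$-scheme with the same properties and with $B_0$ nonempty. After shrinking we have the following.
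\begin{enumerate}
\item The pair $(Y^\sharp,S^\sharp)$ extends to a smooth pair $(\Y^\sharp,\CS^\sharp)$ over $B_0$. Parts (1) and (2) of Proposition \ref{P:TWIST} hold in every geometric fiber.
\item The classes in $\Lambda$ are line bundles on $\CS$, and $h$ is relatively ample.
\item The $\Gamma_j$ form families of geometrically integral curves. We call a point of $\Gamma$ \emph{special} if it is singular on the support of $\Gamma$ or is excluded in Proposition \ref{P:TWIST}(2). The number of special points in a fiber is bounded.
\item Let $\D\subset\X$ be the closure of the fixed subset, and let $\D'\subset\Y_1$ be the closure of $\D\cap(\Y_1\setminus\CS)$. Then $\D'$ contains no fiber $S_b$. So the curves in $\D'\cap S_b$ have bounded degree.
\end{enumerate}

\subsection{Balanced curves}

An immersed tree $f:C\to S_b^\sharp$ is \emph{balanced} if $f^*N^\sharp$ is trivial. Its \emph{class} is the class of its image cycle in $\Pic S_b$.

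\begin{prop}\label{P:BALANCED}
Every nonempty open subset of $B_0$ contains, for infinitely many $p$, a point $b\in B_0(\Fp)$ such that $S_b$ has two elliptic pencils $|G^+|$ and $|G^-|$ with these properties:
\begin{enumerate}
\item $G^\pm\notin\Lambda_\BQ$, and $G^++G^-=2lh$ for an integer $l\asymp\sqrt p$;
\item $G^\pm\cdot h=lh^2$ and $G^+\cdot G^-=2l^2h^2$;
\item each pencil has at least six nodal fibers whose normalizations lift to balanced curves.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{P:FAMILY}(2), the open set has a complex point whose K3 surface $S_*$ has Picard number $20$. Such a surface is defined over a number field. For large $p$, it has a reduction of the form $S_b$ with $b$ in the open set. By \cite[Theorem 1]{Sh}, the fact used in the proof of Lemma \ref{L:PENCIL} holds for every reduction above the primes in question, so the lemma applies to these $S_b$.

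If $N\notin\BQ h$, put $\nu_0=h^2N-(h\cdot N)h$. Otherwise take any $\nu_0\in\Lambda'\cap h^\perp$ for which $-\nu_0^2/2$ is not a square. For any index $i$, the pencils $G^\pm=G_i^\pm$ of Lemma \ref{L:PENCIL} satisfy (1) and (2) with $l=a/c_i$. Moreover
$$N\cdot G^\pm=l\,N\cdot h,\qquad\Gamma_j\cdot G^\pm=l\,\Gamma_j\cdot h+O(\sqrt a).$$
In Case A every nodal fiber is balanced, and we are done. In Case B take $E=12e_1$ and fix a small $\delta>0$.

\smallskip\noindent\emph{Step 1.} We choose $n$, $\varepsilon$ and $i$ so that every branch of every nodal fiber of $|G_i^\pm|$ meets every branch of the support of $\Gamma$ with multiplicity at most $\delta a$.

Fix a sign and drop it from the notation. Call a point on the normalization of $\Gamma_j$ \emph{bad for $i$} if this bound fails there for a nodal fiber of $|G_i|$. Let $M$ bound the multiplicities of the branches of the $\Gamma_j$, and put $\varepsilon=\delta/100M$. If two smooth branches both meet a branch of $\Gamma_j$ with multiplicity greater than $\delta a$, they meet each other with multiplicity greater than $\delta a/M$. By Lemma \ref{L:PENCIL}(3), a point is therefore bad for at most one index.

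To count the bad points, renumber so that $s=F_1\cdot F_2$ is the largest of the numbers $F_i\cdot F_j$. The class $A=3(F_1+F_2)$ is nef and big, so $h^0(A)=9s+2=:z$. Also $(A-F_i)^2\ge6s$ and $(A-F_i)\cdot h>0$, so $h^0(A-F_i)\ge z/3$. Sections of $A$ restrict injectively to $\Gamma_j$ when $\delta$ is small, because then $(A-\Gamma_j)\cdot F_1<0$.

We get a linear series of degree $A\cdot\Gamma_j<p$ on the normalization of $\Gamma_j$, which has some genus $g$. Its order sequence is classical, and its ramification divisor has degree
$$z\bigl(A\cdot\Gamma_j+(z-1)(g-1)\bigr)\le C_1za,$$
with $C_1$ independent of $n$ and $p$ \cite[\S1]{SV}. At a bad point at least $z/3$ of the vanishing orders exceed $\delta a$. Since $z\le\delta a/6$, the point has multiplicity at least
$$z\delta a/3-z^2/2\ge z\delta a/4$$
in the ramification divisor. So $\Gamma_j$ has at most $4C_1/\delta$ bad points. If $n$ is large, some index $i$ has no bad point for either sign.

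\smallskip\noindent\emph{Step 2.} Let $G=G_i^\pm$, and let $f:\BP^1\to S_b$ normalize a nodal fiber. Give $x\in\BP^1$ the weight $\ord_x f^*\Gamma$. The total weight is $\Gamma\cdot G$, and each weight is at most a constant times $\delta a$. If $f(x)\in\Gamma$ is not special, we may send $x$ to the point of $S_b^\sharp$ provided by Proposition \ref{P:TWIST}(2). This raises $\deg f^*N^\sharp$ by the weight of $x$, and the choices at different points are independent. So we need a set of nonspecial points of total weight exactly $-N\cdot G$. This number is a positive multiple of $12e_1$, and \eqref{E:BETWEEN} gives $(N+\Gamma)\cdot G\asymp a$.

The pencil maps the normalization of $\Gamma_1$ to $\BP^1$ with degree $D\asymp a$, and $D<p$. By the Hurwitz formula, at most two fibers of this map have fewer than $D/4$ points. By Lemma \ref{L:PENCIL}(4), at least six nodal fibers remain. On each of them at least $D/20$ points have multiplicity at most $4$. So there are at least $D/80-O(1)$ nonspecial points with one and the same weight $w\in\{e_1,2e_1,3e_1,4e_1\}$. Keep these points in reserve.

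Among any $w$ integers, some nonempty subset has sum divisible by $w$. Hence all but fewer than $w$ of the other nonspecial points can be grouped into blocks of at most $w$ points, each block of weight divisible by $w$. If $\delta$ is small enough, the special and ungrouped points together weigh less than $(N+\Gamma)\cdot G$, and each block weighs less than the reserve. Take blocks as long as their total weight does not exceed $-N\cdot G$. The deficit is a multiple of $w$ and is at most the weight of the reserve, so reserve points make it up exactly.
\end{proof}

\begin{cor}\label{C:CURVES}
After shrinking $B$, the following hold.
\begin{enumerate}
\item There is a family of balanced curves $R_b$, $b\in B_0$, with smooth domains and with class a positive multiple of $h$. No $R_b$ is contained in $\D'\cup\Gamma$.
\item For a Zariski dense set of points $b$ of $B_0$, with values in the fields $\Fp$, there is a balanced curve $R'\not\subset\D'$ in $S_b^\sharp$ with smooth domain and class outside $\Lambda_\BQ$. A branch of $R'$ meets a branch of $R_b$ transversely at a point off $\Gamma$.
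\end{enumerate}
\end{cor}

\begin{proof}
Let $\BP^1\to\BP^1$ have degree $D$ prime to $p$. Among any five of its fibers, one has at least $D/10$ unramified points. Otherwise the ramification would exceed $5\cdot\frac9{20}D>2D-2$.

Take $b$ as in Proposition \ref{P:BALANCED} with $p$ large, and a balanced nodal fiber $R^+$ of $|G^+|$. The pencil $|G^-|$ has degree $2l^2h^2$ on $R^+$, while $R^+\cdot\Gamma=O(l)$. So some balanced nodal fiber $R^-$ of $|G^-|$ meets $R^+$ transversely at a point off $\Gamma$. Join their normalizations at this point. The resulting tree has class $2lh$. By Lemma \ref{L:SEMIREG} it extends over an \'etale neighborhood of $b$ in $B_0$, and so does its lift to $\CS^\sharp$. The generic member is irreducible, because $G^\pm\notin\Lambda$. Its degree is large, so it does not lie in $\D'\cup\Gamma$. This proves (1).

For (2), apply Proposition \ref{P:BALANCED} again, with the family $R_b$ now fixed. The pencil $|G^+|$ has degree $D\asymp\sqrt p$ on $R_b$, while $R_b\cdot\Gamma$ is constant. The same count gives $R'$.
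\end{proof}

\section{Existence and Density of Rational Curves}

Keep the notation of \S\ref{S:SETUP}. We derive a contradiction from the assumption
\begin{quote}
$(*)$\quad every rational curve on the geometric generic fiber of $\X\to B$ lies in $\D$.
\end{quote}

The scheme $\U=\X\setminus\Y_2$ is smooth over $B$, and its restriction to $B_0$ is $\Y^\sharp\setminus\CS^\sharp$. Let $\M\to B$ be the space of immersed trees in the fibers of $\U$ that are not contained in $\D$. Let $\M^\sharp\to B_0$ be the space of immersed trees in the fibers of $\Y^\sharp$ that meet $\Y_1\setminus\D'$. The trees disjoint from $\CS^\sharp$ form an open subspace of $\M^\sharp$, equal to $\M\times_BB_0$. Assumption $(*)$ implies that the generic fiber of $\M\to B$ is empty.

For $b\in B_0(\Fp)$, let $(\CO,\m)$ be the completed strict henselization of $B$ at $b$, and put $\CO_0=\CO/(t)$. Both rings are regular.

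\subsection{The obstruction form of a one-parameter family}

Let $Z$ be a smooth connected affine curve, \'etale over the fiber $\M_b$. We say that $Z$ \emph{lifts modulo} an ideal $I\subset\m$ if $\M\times_B\Spec\CO/I$ is smooth over $\CO/I$ along $Z$. In that case, consider the obstruction to extending the family of curves from $\CO/I$ to $\CO/\m I$. Pairing it with vector fields on $Z$ as in \S\ref{S:OB} gives
$$o_I(Z)\in(I/\m I)\otimes_{\Fp}H^0(Z,\Omega^1_Z).$$
This element is compatible with enlarging $I$. For $\m I\subset J\subset I$, the curve $Z$ lifts modulo $J$ if and only if $o_I(Z)$ vanishes modulo $J$.

\begin{lem}\label{L:RANK}
There is a nonzero $\varphi\in\m$ such that $Z$ lifts modulo $I$ exactly when $\varphi\in I$. For every such $I$, the tensor $o_I(Z)$ has rank at most one.
\end{lem}

\begin{proof}
At a closed point of $Z$ we have $h^0(N_f)=h^1(N_f)=1$. So the completed local ring of $\M$ is $\CO[[w]]/(y)$. By $(*)$, $y$ divides a nonzero element of $\CO$. Prime elements of $\CO$ remain prime in the factorial ring $\CO[[w]]$. Hence $y$ is a unit times some nonzero $\varphi\in\m$. This proves the first assertion. The second follows by taking $J=\m I+(\varphi)$.
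\end{proof}

\subsection{Curves whose class does not lie in $\Lambda$}

Let $f$ be a balanced curve. There is an exact sequence
$$0\to\omega_C\to N_f\to f^*N^\sharp=\CO_C\to0,$$
so $h^0(N_f)=h^1(N_f)\le1$. Near $f$, the pullback of $\CO(\CS^\sharp)$ to the universal curve over $\M^\sharp$ is trivial. Its canonical section is therefore a function $u$ on $\M^\sharp$, defined up to a unit. A curve lies in $\CS^\sharp$ if $u=0$, and is disjoint from $\CS^\sharp$ otherwise. If $h^0(N_f)=1$, then $du$ is nonzero on $H^0(N_f)$.

\begin{lem}\label{L:POLE}
Let $f\in\M_b^\sharp$ be a balanced curve with class outside $\Lambda_\BQ$. Then $\M_b^\sharp$ is a smooth curve at $f$, with coordinate $u$. Let $Z$ be a punctured neighborhood of $f$ in it, and let $\varphi$ be given by Lemma \ref{L:RANK}. Then $t\nmid\varphi$, and
$$o_{(\varphi)}(Z)=\varphi\otimes\eta',\qquad\ord_{u=0}\eta'=-1.$$
\end{lem}

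\begin{proof}
The completed local ring of $\M^\sharp$ at $f$ is $\CO_0$ or $\CO_0[[u]]/(y)$. The locus $u=0$ does not dominate $B_0$ near $f$, because the generic Picard lattice is $\Lambda$. In particular $y\ne0$, and all components of $\M^\sharp$ through $f$ have the dimension of $B_0$.

Suppose one of them dominates $B_0$. Its generic point has $u\ne0$, so it is an isolated point of a fiber of $\M\to B$. Since $h^0=h^1$ for the normal bundle, every component of $\M$ has dimension at least $\dim B$. A component through an isolated point of a fiber therefore dominates $B$, contrary to $(*)$.

So no component through $f$ dominates $B_0$. As in Lemma \ref{L:RANK}, the local ring must be $\CO_0[[u]]/(\varphi_0)$ with $0\ne\varphi_0\in\CO_0$. This gives the first assertion.

The pullback of $\omega_{\Y^\sharp/B_0}$ to the universal curve is trivialized by $u\Omega$. Using this trivialization, pair $\partial/\partial u$ with the obstruction to extending the universal family modulo $\m\varphi_0$. The result is $\varphi_0\,g(u)$, with $g$ regular at $u=0$. The curve $f$ does not lift to $\CO_0/\m\varphi_0$, so $g(0)\ne0$. In terms of $\Omega$, the obstruction on $Z$ is thus $\varphi_0\otimes g(u)\,du/u$.

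Over $\CO_0$, then, $Z$ lifts modulo $\varphi_0$ but not modulo $\m\varphi_0$. So the image of $\varphi$ in $\CO_0$ is a unit times $\varphi_0$, and $\eta'$ is a nonzero constant times $g(u)\,du/u$.
\end{proof}

\subsection{The curve whose class lies in $\Lambda$}

We turn to the family $R$ of Corollary \ref{C:CURVES}, which is a section of $\M^\sharp\to B_0$.

\begin{lem}\label{L:MOVE}
Along $R$, the map $\M^\sharp\to B_0$ is smooth of relative dimension one.
\end{lem}

\begin{proof}
Along $R$, the space $\M^\sharp$ is locally a closed subspace of a smooth curve over $B_0$. By semicontinuity it suffices to show that $\M_b^\sharp$ has dimension one at $R_b$ for a dense set of $b$. Take $b$ and $R'$ as in Corollary \ref{C:CURVES}(2). Join $R_b$ and $R'$ at the transverse point to form a balanced tree $f$. By Lemma \ref{L:POLE}, both $f$ and $R'$ move in smooth one-parameter families. Let $v$ and $v'$ be their first order deformations. Both are everywhere transverse to $S_b^\sharp$. In particular, $R_b$ is transverse at the node to the surface swept out by $R'$.

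We check that $v$ preserves the node. On the domain of $R'$, it is a section of $N_{R'}$ with at most a simple pole at the node, in the direction of $R_b$. It smooths the node exactly when the pole is present \cite[Lemma 2.6]{GHS}. Its image in $N_{R'}/\CO v'\cong\CO_{\BP^1}(-2)$ has at most one simple pole, so it is zero. By transversality, the pole is absent.

Thus $v$ induces a nonzero section of $N_{R_b}$. If $R_b$ were isolated in $\M_b^\sharp$, its local ring would be $\Fp[u]/(u^j)$ with $j\ge2$. By transversality, the universal deformation of $R_b$ can be joined to a deformation of $R'$. This gives a deformation of $f$ over $\Fp[u]/(u^j)$. The deformations of $f$ and $R'$ extend modulo $u^{j+1}$, and that of $R_b$ does not. This contradicts Lemma \ref{L:ADD}.
\end{proof}

After shrinking $B$, let $\mathcal Z\to B_0$ be an irreducible affine \'etale neighborhood of $R$ in $\M^\sharp$, smooth over $B_0$, on which $u=0$ defines the section $R$. Put $\mathcal Z^\circ=\{u\ne0\}$. Along $\mathcal Z^\circ$, the space $\M$ is cut out by one equation in a smooth curve over $B$. The equation is divisible by $t$, and it is nonzero by $(*)$. Let $t^k$ be the largest power of $t$ that divides it. The family over $\mathcal Z^\circ$ lifts modulo $t^k$. Its obstruction modulo $t^{k+1}$ is $t^k\otimes\eta$, for a nonzero relative $1$-form $\eta$ on $\mathcal Z^\circ$.

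\begin{lem}\label{L:RESIDUE}
The residue of $\eta$ along $u=0$ vanishes. In particular $\ord_{u=0}\eta\ne-1$.
\end{lem}

\begin{proof}
We may work at a very general complex point $b\in B_0$ of the original family. The curves over a small circle $|u|=\epsilon$ sweep out a $3$-cycle $\gamma$ in $Y_b\setminus S_b$. We transport it to the nearby fibers of $\U$.

We first show that $\gamma$ is rationally homologous to zero in the nearby smooth fibers of $\X$. The ruled surface over $\mathcal Z_b$ maps rationally to the projective variety $Y_b$, and the map becomes regular after blowups over $u=0$. So $\gamma$ bounds in $Y_b$. In the exact sequence
$$H_4(Y_b)\to H_2(S_b)\to H_3(Y_b\setminus S_b)\to H_3(Y_b),$$
the middle map sends a cycle to the circle bundle over it, called its tube. Hence $\gamma$ is homologous to the tube over some $c\in H_2(S_b)$.

For every $b'\in B_0$ near $b$, the cycle $\gamma$ lies on the complex surface swept out by $\mathcal Z_{b'}^\circ$. So
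$$2\pi i\int_c\Res\Omega_{b'}=\int_\gamma\Omega_{b'}=0.$$
By Proposition \ref{P:FAMILY}(2), $c\in\Lambda$. A multiple of $c$ is thus $c_1+c_2$, where $c_i$ is cut out by a divisor on the $i$-th component. The tube over $c_i$ bounds in the complement of $S_b$ in that component. A nearby smooth fiber is obtained by removing tubular neighborhoods of $S_b$ from the two components and gluing along the boundary circle bundles. In it, the tubes taken on the two sides agree up to sign. So a multiple of $\gamma$ bounds there.

Now restrict to a disk with coordinate $t$ through $b$. We have shown that $\int_\gamma\Omega_t=0$, and we compute this integral in a second way. Over a thin annulus $Q$ around $|u|=\epsilon$, the lifted family is a map $\BP^1\times Q\to\U$ defined modulo $t^k$. Divide $\BP^1$ into two closed disks $D_0$ and $D_\infty$ along a circle. Each set $D_i\times\{|u|=\epsilon\}$ has Stein neighborhoods, and $\U$ is smooth over the base. So near each of them the map extends to a holomorphic family of maps $g_{i,t}$. On the overlap, $g_{0,t}$ and $g_{\infty,t}$ differ by $t^k\xi+O(t^{k+1})$, where the normal component of $\xi$ represents the obstruction.

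In the fiber over $t$, the cycle $\gamma$ is represented by the two chains $g_{i,t}(D_i\times\{|u|=\epsilon\})$ together with short segments joining their boundaries. The first two chains lie on complex surfaces and contribute nothing. The segments give
\begin{align*}
\int_\gamma\Omega_t&=\pm\,t^k\int_{\partial D_0\times\{|u|=\epsilon\}}\iota_\xi\Omega+O(t^{k+1})\\
&=\pm(2\pi i)^2\,t^k\Res_{u=0}\eta_b+O(t^{k+1}).
\end{align*}
Hence the residue is zero.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:MAIN}}

Over a nonempty open subset of $B_0$, the form $\eta_b$ is nonzero and has the same order at $u=0$ as $\eta$. Choose $b$ in this subset and $R'$ as in Corollary \ref{C:CURVES}(2). Let $\varphi$ and $\eta'$ be attached to $R'$ by Lemma \ref{L:POLE}, and let $f=R_b\cup R'$ as before.

At the node, each of $R_b$ and $R'$ is transverse to the surface swept out by the other. So the two surfaces meet along a smooth curve that is \'etale over both parameter curves. This curve parameterizes deformations of $f$ that keep the node. By Lemma \ref{L:POLE} applied to $f$, it is also \'etale over $\M_b^\sharp$ at $f$. Let $Z$ be a punctured neighborhood of $f$ in it. We pull back $\eta_b$ and $\eta'$ to $Z$, which does not change their orders at the puncture.

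Put $I=(t^k,\varphi)\subset\CO$. Both families lift modulo $I$, and the two lifted surfaces still meet transversely. So the family of unions over $Z$ lifts modulo $I$. By Lemma \ref{L:ADD}, its obstruction is
$$o_I(Z)=t^k\otimes\eta_b+\varphi\otimes\eta'.$$
The elements $t^k$ and $\varphi$ of $\m$ are coprime, so they are linearly independent in $I/\m I$. The forms $\eta_b$ and $\eta'$ have different orders at $u=0$, by Lemmas \ref{L:POLE} and \ref{L:RESIDUE}, so they too are linearly independent. Thus $o_I(Z)$ has rank two. This contradicts Lemma \ref{L:RANK}, and $(*)$ is false.

The proper closed subset fixed in \S\ref{S:SETUP} was arbitrary, and the union of all rational curves is Galois invariant. So rational curves are Zariski dense on the geometric generic fiber of $\X\to B$, and hence on its very general complex fiber. By Proposition \ref{P:FAMILY}(3), this fiber is a very general deformation of $X$, and it specializes to $X$. A rational curve specializes to a nonempty union of rational curves, so $X$ contains a rational curve.\qed

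\end{document}
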